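# The Apollonian gasket has the least dimension among all disk packings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let δ = 1.305686… be the Hausdorff dimension of the Apollonian gasket. We prove that the residual set of every packing by round disks has positive δ-dimensional Hausdorff measure, and that every complete packing of a domain by smaller disks satisfies $\sum r_i^\delta=\infty$. This solves a problem posed by Melzak in 1966. We also determine the order of the least area that $n$ disks can leave uncovered in a square, and we characterize equality for geometrically finite Kleinian packings.

## 1. Introduction

A *packing* is a finite or infinite family of pairwise disjoint open disks in $\mathbb R^2$. Its *residual set* $E$ is the complement of their union. A packing of an open set is *complete* if it covers that set up to zero area. Its *exponent* is $\inf\{s:\sum r_i^s<\infty\}$, where the $r_i$ are the radii.

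For an Apollonian packing, the exponent and the dimension of the gasket are the same number δ [B], now known to high precision [VW]. Melzak [Me] asked whether the Apollonian packing is minimal among all packings.

**Previous results.** Larman [La] proved that the residual set of any disk packing in a square has dimension at least 1.03. Maio and Ntalampekos [MN] obtained a universal lower bound $K>1$ in arbitrary open sets, and they record Melzak's problem as open. I know of no better general bound. Wilker [W] showed that the possible exponents form an interval with right endpoint 2, and suggested that its left endpoint is δ and is attained. Conjecture 5.1 of [LM] asserts the minimality of the gasket among limit sets of acylindrical hyperbolic 3-manifolds.

**New results.** Write $\mathcal H^\delta_\infty(A)$ for the infimum of $\sum\rho_j^\delta$ over covers of $A$ by open disks of radii $\rho_j$.

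**Theorem 1.** *For each $\kappa\in(0,1]$ there is $c(\kappa)>0$ with the following property. Take any packing, a point $\zeta\in E$, and $r>0$. Suppose that ζ lies on the boundary of a packing disk of radius $r$, or that all radii are at most $r$. Then*
$$\mathcal H^\delta_\infty\big(E\cap \overline B(\zeta,\kappa r)\big)\ge c(\kappa)\,r^\delta .$$

**Theorem 2.** *For any packing and any open set $U$ meeting $E$, we have $\mathcal H^\delta(E\cap U)>0$. If $E\cap U$ has zero area, then the disks meeting $U$ satisfy $\sum r_i^\delta=\infty$.*

This applies to every packing of a connected open set by at least two disks. The least dimension and the least exponent therefore both equal δ, and Wilker's interval is $[\delta,2]$.

**Theorem 3.** *The least area left uncovered by $n$ disjoint disks of arbitrary radii in the unit square lies between $c\,n^{1-2/\delta}$ and $C\,n^{1-2/\delta}$, for absolute constants $c,C>0$.*

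**Theorem 4.** *Let $G$ be a geometrically finite Kleinian group whose domain of discontinuity is a disjoint union of at least three round disks. Its limit set has dimension at least δ, with equality if and only if it is a Möbius image of the Apollonian gasket.*

Theorem 4 gives the bound and the equality case conjectured in [LM] when the convex core has totally geodesic boundary. It does not address general acylindrical manifolds.

**Method.** Our construction resembles an idea of Liu and Pego [LP, §9], which drew our attention to packings. They encode an arbitrary full packing as a countable power diagram, so that a single potential, built from the lower envelope of the powers $|\zeta-c_i|^2-r_i^2$, carries the whole packing. We work with normalized powers on hyperbolic 3-space, and keep the three lowest instead of the lowest.

For the Apollonian packing, the Patterson–Sullivan eigenfunction is a function Φ of these three values. We show that the mixed second derivatives of Φ are nonpositive. As a result, a truncation of Φ evaluated on *any* packing is a subsolution of the same equation, and a maximum principle gives Theorem 1.

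Transplanting an extremal function in this way is in the spirit of Ahlfors [A]. Section 3 uses a two-point maximum principle, a technique familiar from Korevaar [K]. The only numerical fact used is $1<\delta<2$.

## 2. Preliminaries

Let $\mathbb H=\{P=(x,v,y):y>0\}$ be hyperbolic space, with Laplacian
$$\Delta=y^2(\partial_x^2+\partial_v^2+\partial_y^2)-y\partial_y .$$
Put $\lambda=\delta(2-\delta)\in(0,1)$. The norm $|P|$ is Euclidean. "At infinity" means along sequences leaving every compact subset of $\mathbb H$.

### Distance functions

For a round disk $D$ in the Riemann sphere, let $d_D$ be the signed distance to the hyperbolic plane spanning $\partial D$, negative on the side of $D$. Put $u_D=\sinh d_D$. If $D$ has center $c$ and radius $r$, this is the normalized power
$$u_D(\zeta,y)=\frac{|\zeta-c|^2-r^2+y^2}{2ry}.$$
In the hyperboloid model $u_D$ is a linear form, and
$$\Delta u_D=3u_D,\qquad |\nabla u_D|^2=u_D^2+1,\qquad \nabla u_D\cdot\nabla u_{D'}=u_Du_{D'}-c_{DD'}. \tag{1}$$
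The constant $c_{DD'}$ is the inversive distance. For disjoint disks it is at least 1, with equality exactly at tangency.

For three disks, the chain rule gives
$$\Delta\big[\psi(u_1,u_2,u_3)\big]=L\psi-2\sum_{i<j}(c_{ij}-1)\,\psi_{ij}, \tag{2}$$
where subscripts on ψ denote derivatives $\partial_i=\partial/\partial u_i$, and
$$L=\sum_i\partial_i^2-2\sum_{i<j}\partial_i\partial_j+\mathcal E^2+2\mathcal E,\qquad \mathcal E=\sum_i u_i\partial_i .$$

**Lemma 5.** *Let $h>0$ satisfy $\Delta h=-h$ on $\mathbb H$; for example, $h=y$. Let $O\subset\mathbb H$ be open, and let $w\in C^{1,1}_{\rm loc}(O)$ be continuous on the closure of $O$ in $\mathbb H$. Suppose that $w\le0$ on $\partial O\cap\mathbb H$, that $w^+/h\to0$ at infinity, and that $(\Delta+\lambda)w\ge0$ a.e. on $\{w>0\}$. Then $w\le0$.*

*Proof.* Otherwise $q=w/h$ has a positive interior maximum. Near that point, $\operatorname{div}(h^2\nabla q)\ge(1-\lambda)hw>0$. This contradicts the strong maximum principle. ∎

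### The Apollonian eigenfunction

The model gasket comes from the half-planes $v<0$ and $v>1$ and the disks of radius $\frac12$ centered at $(k,\frac12)$, $k\in\mathbb Z$. It is the limit set of the group Γ generated by the reflections in the four walls of the Coxeter polyhedron
$$\mathcal C=\{P\in\mathbb H:\ 0\le x\le\tfrac12,\ v\le\tfrac12,\ |P|\ge1\}.$$

We use the following results of Sullivan [S]. A nonelementary geometrically finite group has an invariant conformal density whose dimension is the Hausdorff dimension of its limit set. This density has no atoms, and its support is the limit set. If the dimension exceeds 1, the associated positive eigenfunction is square integrable on the quotient.

For Γ this gives a Radon measure μ on the plane, whose support is the model gasket, such that
$$F=y^\delta H,\qquad H(P)=\int|P-\zeta|^{-2\delta}\,d\mu(\zeta),$$
defines a Γ-invariant solution $F$ of $(\Delta+\lambda)F=0$. The measure μ lives in $0\le v\le1$. It is invariant under $x\mapsto x+1$ and $v\mapsto1-v$.

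Off the support of μ in $\mathbb R^3$, the function $H$ is analytic and even in $y$. It satisfies the Euclidean equation
$$\operatorname{div}(|y|^{2\delta-1}\nabla H)=0. \tag{3}$$

Let $\overline{\mathcal C}$ be the closure of $\mathcal C$ in $\mathbb R^3$. On $\overline{\mathcal C}$,
$$H\asymp|P|^{1-2\delta},\qquad H\sim c\,|P|^{1-2\delta}\quad\text{as }|P|\to\infty. \tag{4}$$
To see this, use periodicity to write
$$H=\int_{0\le x'<1}\ \sum_{k\in\mathbb Z}\big((x-x'-k)^2+(v-v')^2+y^2\big)^{-\delta}\,d\mu(x',v').$$
On $\overline{\mathcal C}$ we have $v\le\frac12$ and $R^2:=v^2+y^2\ge\frac34$. So $(v-v')^2+y^2$ is at least $R^2-\frac14$ and equals $R^2+O(R)$. Comparing the sum with an integral gives (4). In particular, $F$ is bounded on $\mathbb H$.

For such $(v,y)$ and all $x$, the same comparison bounds each derivative of $H$ of order $k$ by $C_kR^{1-2\delta-k}$. The first derivative of a 1-periodic function is bounded by the supremum of any higher derivative. Hence:

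> **(5)** Every derivative of $H$ that involves $\partial_x$ is $O(R^{-N})$ for all $N$.

## 3. Monotonicity of $F$

Put
$$a=v^2+y^2-\tfrac14,\qquad b=(v-1)^2+y^2-\tfrac14,\qquad W=\{P\in\mathbb H: x=\tfrac12,\ a\ge\tfrac12,\ b\ge\tfrac12\}.$$
Thus $W$ is the face $x=\frac12$ of $\mathcal C$ together with its mirror image in $v=\frac12$.

**Proposition 6.** *We have $F_x\ge0$ on $\mathcal C$, and $F_{xx}\le0$ on $W$.*

*Proof.* Let $K$ be the supremum of $H(P)/(t^\delta H(Q))$ over all
$$P,Q\in\overline{\mathcal C},\qquad Q=tP+(\alpha,\beta,0),\qquad 0<t\le1,\quad\alpha,\beta\ge0 .$$
For points of $\mathbb H$ this ratio is $F(P)/F(Q)$. It suffices to prove $K\le1$. That gives $F_x\ge0$, and the second claim follows because $F_x=0$ on $x=\frac12$. Suppose that $K>1$.

*Step 1: the supremum is attained.* Since $0\le x_Q\le\frac12$ and $tv_P\le v_Q\le\frac12$,
$$1\le|Q|^2\le t^2|P|^2+\tfrac12 .$$
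Thus $|Q|\le\sqrt2\,t|P|$, and by (4) the ratio is at most $Ct^{\delta-1}$. So $K<\infty$. Along a maximizing sequence $t$ is bounded below, and then so is $|Q|/|P|$, by (4).

If $|P|\to\infty$, the asymptotic formula in (4) bounds the ratio by $(1+o(1))t^{\delta-1}$, a contradiction. We may therefore fix a maximizer $P,Q,t,\alpha,\beta$. The map $g(X)=tX+(\alpha,\beta,0)$ is not the identity.

*Step 2: folding.* Give $\mathbb H$ the coordinates $(x/y,\ v/y,\ 1/y)$. For a pair of points of $\mathbb H$, the conditions $\alpha\ge0$, $\beta\ge0$, $t\le1$ say respectively that the three coordinates of the first point are at most those of the second.

The reflections in the walls through a given point of $\overline{\mathcal C}$ generate a finite group. So any nearby point of $\mathbb H$ can be *folded* into $\mathcal C$ by repeatedly reflecting it in one of these walls, when it lies on the wrong side of that wall. Folding preserves $F$. Each reflection changes just one coordinate:

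- the reflections in $x=\frac12$, $v=\frac12$ and $|P|=1$ lower the first, second and third coordinate, respectively;
- the reflection in $x=0$ raises the first coordinate, and is needed only if initially $x<0$.

*Step 3: if $\beta>0$, then $v_P>0$.* Otherwise $v_P\le0$, and the integral formula gives $H_v(P)>0$. For $0<\varepsilon'\ll\varepsilon\ll1$ put
$$P'=P+(0,\varepsilon,\varepsilon'),\qquad Q'=Q+(0,0,t\varepsilon')\in\mathcal C .$$
This pair is ordered, and $F(P')>KF(Q')$. Folding $P'$ only lowers its coordinates. This contradicts the definition of $K$.

It follows that if $t=1$, then $|Q|^2\ge|P|^2+\alpha^2+\beta^2>1$. In that case $Q$ is not on the spherical wall.

*Step 4: $F(X)\le KF(gX)$ for all $X\in\mathbb H$ near $P$.* First note three special cases.

- If $\alpha=0$ and $x_P=0$, then $x_Q=0$.
- If $\alpha=0$ and $x_Q=\frac12$, then $t=1$ and $x_P=\frac12$.
- If $\beta=0$ and $v_Q=\frac12$, then $t=1$ and $v_P=\frac12$.

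In each case $g$ commutes with the reflection in the wall named. We may then assume that both $X$ and $gX$ lie on the correct side of that wall.

Now fold $X$ and $gX$ into $\mathcal C$. The reflections used have Euclidean conformal factor 1 at $P$ and $Q$, respectively. So the parameters of the folded pair tend to $(t,\alpha,\beta)$ as $X\to P$. Any strict inequality among $\alpha\ge0$, $\beta\ge0$, $t\le1$ therefore persists.

If one of the three is an equality, Step 3 and the special cases show that folding neither raises the corresponding coordinate of $X$ nor lowers that of $gX$. So the folded pair is ordered, which proves the claim.

*Step 5: conclusion.* The function $w=Kt^\delta H\circ g-H$ solves (3), is nonnegative in a Euclidean neighborhood of $P$, and vanishes at $P$.

If $y_P>0$, then $w$ vanishes near $P$ by the strong maximum principle. If $y_P=0$, the divergence theorem shows that the $|y|^{2\delta-1}$-weighted mean of $w$ over spheres about $P$ is independent of the radius. This mean is zero, so again $w$ vanishes near $P$.

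By analyticity, $F=K\,F\circ g$ on $\mathbb H$. Taking suprema gives $K=1$, a contradiction. ∎

## 4. The mixed derivatives

In this section $u_1,u_2,u_3$ belong to three mutually tangent model disks:
$$u_1=\frac vy,\qquad u_2=\frac{1-v}y,\qquad u_3=\frac{|P|^2-v}{y}.$$
For $\{i,j,k\}=\{1,2,3\}$ put
$$z=x/y,\qquad p_i=u_j+u_k,\qquad z_i=p_i-z .$$
Then
$$\sigma(u):=u_1u_2+u_1u_3+u_2u_3=1+z^2 .$$
The map $P\mapsto u$ identifies $\{x\ge0\}\subset\mathbb H$ with $\{\sigma\ge1,\ u_1+u_2>0\}$.

Since $F$ is analytic and even in $x$, we can write $F=\Phi(u_1,u_2,u_3)$ with Φ analytic up to and across $\sigma=1$. The reflections in $v=\frac12$ and $|P|=1$ exchange $u_1\leftrightarrow u_2$ and $u_2\leftrightarrow u_3$. So Φ is symmetric. By (2), $(L+\lambda)\Phi=0$.

Define
$$\mathcal R=\{0\le2z\le\min(p_1,p_2,p_3)\},\qquad W_i=\mathcal R\cap\{2z=p_i\}.$$
Then $\mathcal C=\mathcal R\cap\{u_1\le u_2\le u_3\}$ and $W_3=W$. Finally, let
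$$\Psi(u_1,u_2)=F(\tfrac12,v,y),\qquad n(v,y)=F_{xx}(\tfrac12,v,y).$$

**Proposition 7.**

1. *On $\mathcal R$, $\Phi_{ij}\le0$ for $i\ne j$.*
2. *On $W$, $\Phi_3=0$, $\Psi_1=\Phi_1$, $\Psi_2=\Phi_2$, $\Psi_{12}\le0$, and $(L+\lambda)\Psi=-y^2n\ge0$.*
3. *On $W\cap\{u_2=u_3\}$, $\Psi_2=0$ and $\Psi_{22}\le0$.*

*Proof.* Write $\varphi_i=\Phi_{jk}$ for $\{i,j,k\}=\{1,2,3\}$, and set
$$V_k=z\,(z_3\varphi_3-z_k\varphi_k),\qquad k=1,2 .$$
The main task is to show that $V_2\le0$ on $W$.

*Step 1: interior equations.* Direct differentiation gives
$$\partial_iL=(L+2\mathcal E+3)\partial_i,\qquad \partial_i\partial_jL=(L+4\mathcal E+8)\partial_i\partial_j .$$
Also $\Delta z=3z$, $|\nabla z|^2=1+z^2$ and $\nabla z\cdot\nabla u_i=zu_i$. Therefore
$$\Delta(z\psi)=z(L+2\mathcal E+3)\psi,\qquad \Delta(z^2\psi)=z^2(L+4\mathcal E+8)\psi+2\psi .$$
Consequently
$$(\Delta+\lambda)(z\Phi_i)=0,\qquad (\Delta+\lambda)(z^2\varphi_i)=2\varphi_i. \tag{6}$$

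The field $p_2\partial_3-p_3\partial_2$ equals $x\partial_x+v\partial_v+y\partial_y$. It commutes with Δ and annihilates $z$. Applying it to $z\Phi_1$ shows that $\Delta+\lambda$ annihilates $z(p_3\varphi_3-p_2\varphi_2)$. Subtracting $z^2(\varphi_3-\varphi_2)$ gives
$$(\Delta+\lambda)V_2=-2(\varphi_3-\varphi_2). \tag{7}$$

*Step 2: identities on $W$.* Put
$$\eta=x^2-\tfrac14,\qquad S_0=v\partial_v+y\partial_y,\qquad S_1=(v-1)\partial_v+y\partial_y .$$
In the coordinates $(\eta,v,y)$ we have $\partial_1=yZ_1$, $\partial_2=yZ_2$ and $\partial_3=y\partial_\eta$, where
$$Z_1=(b-\eta)\partial_\eta-S_1,\qquad Z_2=(a-\eta)\partial_\eta-S_0 .$$
Hence
$$\varphi_1=y^2\partial_\eta Z_2F,\qquad\varphi_2=y^2\partial_\eta Z_1F,\qquad\varphi_3=y^2(Z_1-1)Z_2F. \tag{8}$$

The function $F$ is even in $x-\frac12=\eta-\eta^2+O(\eta^3)$. So
$$F=\Psi+n\,(\tfrac12\eta^2-\eta^3)+O(\eta^4). \tag{9}$$
Substitute this in (8) and use $S_1a=a+b-\frac12$. Modulo $O(\eta^2)$,
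$$\begin{aligned}
y^{-2}\varphi_1&=an-\big[(6a+2)n+S_0n\big]\eta,\\
y^{-2}\varphi_2&=bn-\big[(6b+2)n+S_1n\big]\eta,\\
y^{-2}\varphi_3&=y^{-2}\Psi_{12}+abn-\big[(6ab+3a+3b-\tfrac12)n+bS_0n+aS_1n\big]\eta .
\end{aligned}$$
To the same order,
$$y^2zz_3=\tfrac14,\qquad y^2zz_2=(\tfrac12+\eta)a,\qquad y^2zz_1=(\tfrac12+\eta)b .$$

Proposition 6 gives $n\le0$ on $W$. The constant terms therefore show that, on $W$,
$$z_1\varphi_1=z_2\varphi_2\le0,\qquad \varphi_3=\Psi_{12}+y^2abn,\qquad V_1=V_2=\tfrac14\big(y^{-2}\Psi_{12}-abn\big). \tag{10}$$
In the η-coefficient of $V_1+V_2$, the derivatives of $n$ cancel. What remains is the key inequality
$$\partial_x(V_1+V_2)=(a-\tfrac12)(b-\tfrac12)\,n\le0\qquad\text{on }W. \tag{11}$$

*Step 3: decay.* Let $h=\sum_i1/p_i$. Each summand is $y$ composed with an isometry, so $\Delta h=-h$. On $\mathcal C\cup W$ we have $y\le h\le3y$.

Since $H$ is even in $x$, its η-derivatives are bounded by suprema of its $x$-derivatives of twice the order. They decay rapidly by (5). So (8) gives, on $\mathcal C$ and for every $N$,
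$$|\varphi_1|+|\varphi_2|\le C_N\,y^{2+\delta}|P|^{-N},\qquad|\varphi_3|\le Cy^{2+\delta}|P|^{1-2\delta}.$$
On $\mathcal C$ we also have $z\le p_3=1/y$ and $p_1,p_2\le C|P|^2/y$. Hence
$$h^{-1}\sum_izp_i|\varphi_i|\le Cy^{\delta-1}|P|^{1-2\delta}\le C\min\big(y^{\delta-1},|P|^{-\delta}\big).$$
By symmetry, $z^2\varphi_i$ and $zz_i\varphi_i$ are $o(h)$ at infinity in $\mathcal R$.

*Step 4: $V_2\le0$ on $W$.* Suppose instead that
$$M=\sup_W\frac{V_2}{x(1-x)y}>0 .$$
By Step 3, the supremum is attained at some $P_0\in W$. The function $V_k$ vanishes where $u_k=u_3$, and $V_1=V_2$ on $W$. So $u_3>\max(u_1,u_2)$ at $P_0$.

Work on $\mathcal R'=\mathcal R\cap\{u_3\ge u_2\}$, where $0<z_3\le z_2$. Its boundary lies in $\{z=0\}\cup\{u_2=u_3\}\cup W_1\cup W_3$. Define
$$w_1=z^2(\varphi_3-\varphi_2)-Mx^2y,\qquad w_2=V_2-Mx(1-x)y .$$
Both functions are nonpositive on this boundary:

- On $z=0$ and on $u_2=u_3$, their first terms vanish.
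- On $W_1$, (10) and symmetry give $z_3\varphi_3=z_2\varphi_2\le0$. So $V_2=0$ and $\varphi_3\le\varphi_2$.
- On $W_3$, we have $z=z_3\le z_2$ and $\varphi_2\le0$. So $w_1\le w_2\le0$.

In the interior, (6) and (7) give
$$\begin{aligned}(\Delta+\lambda)w_1&=2z^{-2}w_1+(1-\lambda)Mx^2y,\\ (\Delta+\lambda)w_2&=-2z^{-2}w_1+(1-\lambda)Mx(1-x)y .\end{aligned}$$
Lemma 5 yields first $w_1\le0$ and then $w_2\le0$. In particular, $\Delta w_2>0$ in the interior.

Near $P_0$ the domain is $\{x\le\frac12\}$, and $w_2(P_0)=0$. Hopf's boundary lemma gives
$$\partial_xV_2(P_0)=\partial_xw_2(P_0)>0 .$$
Exchanging the indices 1 and 2 gives $\partial_xV_1(P_0)>0$. Together these contradict (11).

*Step 5: conclusion.* By Step 4 and (10), $\Psi_{12}\le y^2abn\le0$ and $\varphi_3\le0$ on $W_3$. By (10) and symmetry, $\varphi_3\le0$ on $W_1\cup W_2$ as well. Lemma 5, applied to $z^2\varphi_3$ on $\mathcal R$ using (6), proves part 1.

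The first-derivative identities in part 2 follow from (9). Restricting $(\Delta+\lambda)F=0$ to $x=\frac12$ gives $(L+\lambda)\Psi=-y^2n$.

On $W\cap\{u_2=u_3\}$ we have $a=\frac12$. Symmetry gives $\Phi_2=\Phi_3=0$ and $\Phi_{22}=\Phi_{33}=y^2n$. By (9), $\Phi_{22}=\Psi_{22}+y^2a^2n$. So $\Psi_{22}=\frac34y^2n\le0$, which proves part 3. ∎

## 5. A subsolution for every packing

For $p=u_1+u_2>0$ define
$$\tau(u_1,u_2)=\frac{4+(u_1-u_2)^2}{4p},\qquad\theta(t)=\frac2{\sqrt3}\sqrt{1+t^2}-t,\qquad\omega=\frac1{\sqrt2}.$$
In the model, the condition $2z\le p_3$ is equivalent to $u_3\le\tau(u_1,u_2)$. The difference
$$\tau(u_1,u_2)-u_2=\frac{1+u_1^2}{p}-\frac{3p}4$$
has the sign of $\theta(u_1)-u_2$. Also, $\theta(t)-t$ has the sign of $\omega-t$.

**Lemma 8.** *Let $u_1,u_2,\dots$ now belong to any disjoint Euclidean disks, of radii $r_1,r_2,\dots$. At each point of $\mathbb H$:*

1. *$u_1+u_2\ge y/(2r_1)+y/(2r_2)>0$;*
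2. *$\sigma(u_1,u_2,u_3)\ge1$, strictly unless the three disks are mutually tangent;*
3. *if $u_1,u_2\le\tau:=\tau(u_1,u_2)$, then $u_3+u_4\ge2\tau$.*

*Proof.* A disk of center $c$ and radius $r$ satisfies $u_D\ge(|\zeta-c|-r)/y+y/(2r)$. Part 1 follows by the triangle inequality.

Let $m_i\ge0$ be constants with $(\sum m_i)^2-2\sum m_i^2=4$. By (1),
$$0\le\Big|\nabla\sum m_iu_i\Big|^2=\Big(\sum m_iu_i\Big)^2-4-2\sum_{i<j}(c_{ij}-1)m_im_j .$$
The function $\sum m_iu_i$ is positive for large $y$, and $\mathbb H$ is connected. So $\sum m_iu_i\ge2$ everywhere.

We choose the constants from the values of the $u_i$ at the given point. For part 2, take
$$m=\big((1+u_2^2)/p,\ (1+u_1^2)/p,\ p\big).$$
At that point $\sum m_iu_i=1+\sigma$. The inequality is strict if some $c_{ij}>1$. For part 3, take
$$m=\big(\tau+\tfrac12(u_2-u_1),\ \tau+\tfrac12(u_1-u_2),\ \tfrac p2,\ \tfrac p2\big).$$
At that point $\sum m_iu_i=2+\frac p2(u_3+u_4-2\tau)$. Both choices have positive entries and satisfy the normalization. ∎

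Fix a packing with at least three disks. On a compact subset of $\mathbb H$, only finitely many $u_D$ take a value below a given bound. Indeed, the corresponding disks are disjoint and have visual size bounded below. So we may list the values $u_D(P)$ in order as $t_1\le t_2\le t_3\le\cdots$. Define
$$\hat t_1=\min(t_1,\omega),\qquad\hat t_2=\min\big(t_2,\theta(\hat t_1)\big),\qquad\hat t_3=\min\big(t_3,\tau(\hat t_1,\hat t_2)\big).$$
By Lemma 8 and the sign relations above, $\hat t$ is the $u$-coordinate triple of a point of $\mathcal C$. The potential of the packing is
$$f=\Phi(\hat t_1,\hat t_2,\hat t_3)>0 .$$

**Proposition 9.** *The function $f$ is in $C^{1,1}_{\rm loc}(\mathbb H)$ and satisfies $(\Delta+\lambda)f\ge0$. There are absolute constants $C_0,c_0>0$ such that*
$$f\le C_0(1+\hat t_1^{\,2})^{-\delta/2}, \tag{12}$$
*and, for ζ and $r$ as in Theorem 1,*
$$f(\zeta,y)\ge c_0\,(y/r)^{\delta-1}\qquad(0<y\le r). \tag{13}$$

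*Proof.* Put $\Theta(t)=\Psi(t,\theta(t))$. Consider four open subsets of $\mathbb H$, where $\tau=\tau(t_1,t_2)$ and $\theta=\theta(t_1)$.

| Set | Condition | $\hat t$ | $f$ |
|---|---|---|---|
| $O_3$ | $t_3<\tau$ | $(t_1,t_2,t_3)$ | $\Phi(t_1,t_2,t_3)$ |
| $O_2$ | $t_2<\tau<t_3$ | $(t_1,t_2,\tau)$ | $\Psi(t_1,t_2)$ |
| $O_1$ | $t_1<\theta<t_2$ | $(t_1,\theta,\theta)$ | $\Theta(t_1)$ |
| $O_0$ | $\omega<t_1$ | $(\omega,\omega,\omega)$ | constant |

Every other point satisfies an equation $u_D=\tau(u_{D'},u_{D''})$, $u_D=\theta(u_{D'})$ or $u_D=\omega$. These analytic equations are nontrivial, because their right sides are positive while $u_D$ changes sign. So the four sets cover $\mathbb H$ up to a null set.

On $O_k$, the set of disks giving the $k$ lowest values is locally constant. For $k=3$ this follows from Lemma 8(3), which gives $t_4>t_3$. Since Φ and Ψ are symmetric, $f$ is smooth on each $O_k$.

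*Regularity.* Clearly $f$ is locally Lipschitz. Let $D_1,D_2,D_3$ realize $t_1,t_2,t_3$. By Proposition 7 and symmetry, on each $O_k$ the gradient of $f$ equals
$$X=\sum_{m=1}^3\Phi_m(\hat t)\,\nabla u_{D_m}.$$
This field is independent of how ties are broken, at every point of $\mathbb H$:

- If $t_m=t_{m+1}$ with $m\le2$, then $\hat t_m=\hat t_{m+1}$, so $\Phi_m(\hat t)=\Phi_{m+1}(\hat t)$.
- If $t_3=t_4$, the point is outside $O_3$, so $\hat t\in W$ and $\Phi_3(\hat t)=0$.

Thus $X$ is locally a continuous selection from finitely many Lipschitz fields. It is therefore locally Lipschitz, and $f\in C^{1,1}_{\rm loc}$.

*The differential inequality.* It now suffices to check it on each $O_k$. By (2) and Proposition 7,
$$(\Delta+\lambda)f=-2\sum_{i<j}(c_{ij}-1)\Phi_{ij}\ge0\qquad\text{on }O_3, \tag{14}$$
$$(\Delta+\lambda)f=(L+\lambda)\Psi-2(c_{12}-1)\Psi_{12}\ge0\qquad\text{on }O_2. \tag{15}$$

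For $O_1$, consider $\Theta(u_1)-\Psi(u_1,u_2)$ at a point with $u_1<\omega$ and $u_2=\theta(u_1)$. By Proposition 7(3), it has zero value, zero gradient and nonnegative Hessian there. Since $L$ is the model Laplacian, $(L+\lambda)\Theta\ge(L+\lambda)\Psi\ge0$. On $O_0$, $(\Delta+\lambda)f=\lambda f>0$.

*The bounds.* On $\mathcal C$ we have $|P|^2\asymp y^2(1+u_1^2)$. So (4) gives
$$f\asymp(\hat t_1+\hat t_2)^{\delta-1}(1+\hat t_1^{\,2})^{1/2-\delta}.$$
The inequality $\hat t_2\le\theta(\hat t_1)$ now yields (12).

Above a point $\zeta\in E$ we have $0<\hat t_1\le\omega$ and $\hat t_1+\hat t_2\ge\min(t_1+t_2,1)$. To prove (13), it remains to show that $t_1+t_2\ge y/(2r)$.

If all radii are at most $r$, this follows from Lemma 8(1). If $\zeta\in\partial D$ and $D$ has radius $r$, then $u_D=y/(2r)\le\frac12$. Were $t_2<u_D$, we would have $t_3\le u_D$, and so $\sigma(t_1,t_2,t_3)\le\frac34$. This contradicts Lemma 8(2). Hence $t_2\ge y/(2r)$. ∎

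By (12), $f=O(y^\delta)$ near every point of the plane that lies inside a packing disk.

## 6. Proofs of Theorems 1–3

**Proof of Theorem 1.** Normalize $\zeta=0$ and $r=1$. If there are fewer than three disks, add small ones far away.

Cover $E\cap\overline B(0,\kappa)$ by open disks $B_j$ of radii $\rho_j$, $j\ge1$. By compactness we may take the cover finite. Let $B_0$ be the exterior of $\overline B(0,\kappa)$ in the sphere. Put $d_j=d_{B_j}$ and
$$O=\{P\in\mathbb H: d_j(P)>0\text{ for all }j\ge0\}.$$

The function $\psi(d)=e^{(1-\delta)d}/\cosh d$ satisfies
$$\psi''+2\tanh d\;\psi'+\lambda\psi=0,\qquad\psi(0)=1,\qquad0<\psi(d)\le2e^{-\delta d}.$$
So $(\Delta+\lambda)\psi(d_j)=0$. Hence
$$w=f-C_0\sum_{j\ge0}\psi(d_j)$$
is a subsolution, and $w\le0$ on $\partial O\cap\mathbb H$.

The set $O$ is Euclidean bounded. Its limit points on $y=0$ lie in $\overline B(0,\kappa)\setminus\bigcup_{j\ge1}B_j$, hence inside packing disks. Near these points $w^+/y=O(y^{\delta-1})\to0$. Lemma 5 with $h=y$ gives $w\le0$ on $O$.

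Choose $\varepsilon=\varepsilon(\kappa)<\kappa$ so small that $2C_0(\varepsilon/\kappa)^\delta\le\frac12c_0\varepsilon^{\delta-1}$. If some $\rho_j\ge\varepsilon$, then $\sum\rho_j^\delta\ge\varepsilon^\delta$. Otherwise the point $(0,0,\varepsilon)$ lies in $O$, with $d_0=\log(\kappa/\varepsilon)$ and $d_j\ge\log(\varepsilon/\rho_j)$. Then (13) gives
$$c_0\varepsilon^{\delta-1}\le2C_0\Big[(\varepsilon/\kappa)^\delta+\sum_{j\ge1}(\rho_j/\varepsilon)^\delta\Big].$$
Thus $\sum\rho_j^\delta\ge c_0\varepsilon^{2\delta-1}/(4C_0)$. ∎

For a bounded plane set $A$, let $A_\rho$ be its open ρ-neighborhood. A maximal ρ-separated subset of $A$ shows that
$$\operatorname{area}(A_\rho)\ge\tfrac\pi4\,\rho^{2-\delta}\,\mathcal H^\delta_\infty(A). \tag{16}$$

**Proof of Theorem 2.** An open disk in $U$ that meets $E$ either lies in $E$ or meets the boundary of a packing disk. In either case, using Theorem 1 in the second, there is a compact set $A\subset E\cap U$ with $\mathcal H^\delta_\infty(A)>0$. This proves the first claim.

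Suppose $E\cap U$ has zero area. For small ρ we have $A_\rho\subset U$, and (16) gives
$$0<c\le\sum_i\rho^{\delta-2}\min(r_i^2,\ r_i\rho),$$
summed over the disks meeting $U$. Each term is at most $r_i^\delta$ and tends to 0 with ρ. If $\sum r_i^\delta$ were finite, dominated convergence would give a contradiction. ∎

**Proof of Theorem 3.** Let $Q=[0,1]^2$ contain $n$ disjoint disks, and let $m$ be the uncovered area. For $\rho\le\frac1{20}$ put $V=\operatorname{area}(Q\cap(E\cap Q)_\rho)$.

The connected set $[\frac1{10},\frac9{10}]^2$ has diameter greater than 1, so it meets $E$. Theorem 1 with $r=\frac12$ and $\kappa=\frac1{10}$, together with (16), gives
$$V\ge c\rho^{2-\delta}.$$

Fix $N\ge8$. For $k\ge0$ put $s_k=2^kN\rho$, and let $n_k$ count the disks with radius in $(s_k,2s_k]$. For such a disk $D_i$, let $\zeta_i$ be its boundary point in the direction $(1,1)$ from its center. Then $B(\zeta_i,r_i/4)\subset Q$.

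By Theorem 1 with $\kappa=\frac18$ and (16), this ball contributes at least $cs_k^\delta\rho^{2-\delta}$ to $V$. For fixed $k$ these balls have bounded overlap. So $n_ks_k^\delta\rho^{2-\delta}\le CV$.

Now bound $V$ by the uncovered area, the area of the small disks, and the ρ-collars of the other disks:
$$V\le m+\pi nN^2\rho^2+4\pi\sum_kn_ks_k\rho\le m+\pi nN^2\rho^2+C'N^{1-\delta}V .$$
Choose $N$ with $C'N^{1-\delta}\le\frac12$. Then $c\rho^{2-\delta}\le2m+C''n\rho^2$. Taking $\rho=\varepsilon n^{-1/\delta}$, with a small absolute ε, gives $m\ge c'n^{1-2/\delta}$.

For the upper bound, inscribe a disk in $Q$. In each corner add the chain of successively tangent disks that touch both sides. What remains is finitely many sequences of similar curvilinear triangles, with geometrically decreasing sizes. Fill each triangle by its Apollonian packing, which is complete.

An Apollonian packing of a bounded curvilinear triangle has $O(\rho^{-\delta})$ disks of radius at least ρ [OS]. Summing a geometric series, the same holds for our packing of $Q$. Its $i$-th largest radius is therefore $O(i^{-1/\delta})$, and its $n$ largest disks leave area $O(n^{1-2/\delta})$. ∎

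## 7. Proof of Theorem 4

Put ∞ inside one of the disks and apply Theorem 2 to the others. This shows that the limit set Λ has dimension at least δ.

Suppose equality holds. Since $\delta>1$, we may conjugate again so that ∞ is a limit point lying on none of the boundary circles. All the disks are then Euclidean, and their potential $f$ is $G$-invariant. Pass to a torsion-free subgroup of finite index, and let $Y$ be the quotient manifold.

*The potential is an eigenfunction.* The convex core of $Y$ is the quotient of $\{t_1\ge0\}$. It has finite volume, and its boundary is totally geodesic with finite area. At distance $d$ from the core, the volume element has the factor $\cosh^2d$. By (12), $f^2\le C\cosh^{-2\delta}d$ there. So $f\in L^2(Y)$.

By [S] there is a positive $F_G\in L^2(Y)$ with $(\Delta+\lambda)F_G=0$. Caccioppoli's inequality puts $\nabla f$ and $\nabla F_G$ in $L^2(Y)$. For compactly supported cutoffs $\chi_k\uparrow1$ with $|\nabla\chi_k|\le1/k$,
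$$\int_Y\chi_kF_G\,(\Delta+\lambda)f=\int_Y\nabla\chi_k\cdot(f\nabla F_G-F_G\nabla f)\longrightarrow0 .$$
Hence $(\Delta+\lambda)f=0$. In particular $f$ is analytic and $O_0$ is empty.

*The functions determine the limit sets.* By (12) and (13), the finite points of Λ are exactly the points of the plane near which $f/y^\delta$ is unbounded.

The model gasket is determined by $F$ in the same way. Indeed, $H(\zeta,y)\ge c\,y^{-2\delta}\mu(B(\zeta,y))$. Since $2\delta>2$, boundedness of $H$ near a point of the plane forces μ to vanish near it.

*Strict inequalities.* The gasket is not invariant under all $x$-translations, so $F_x\not\equiv0$. Proposition 6 and Hopf's lemma give $F_{xx}<0$ on the relative interior of $W$. By (15), $O_2$ is empty. Moreover $\varphi_1=y^2aF_{xx}\not\equiv0$ on $W$. By (6), the strong maximum principle and symmetry, $\Phi_{ij}<0$ in the interior of $\mathcal R$ for all $i\ne j$.

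*Three disks are mutually tangent.* The cell $\{u_D=t_1\}$ of a disk $D$ is a convex polyhedron with a two-dimensional face. On that face $t_1=t_2\le\omega$. The surface $u_D=\omega$ is not totally geodesic, so $t_1=t_2<\omega$ at some point. Near this point $t_2<\tau(t_1,t_2)$. Since $O_2$ is empty, $O_3$ is nonempty.

At a point of $O_3$, the three disks giving the lowest values must be mutually tangent. Otherwise Lemma 8(2) would place $(t_1,t_2,t_3)$ in the interior of $\mathcal R$, and (14) would be strict.

Let $g$ be a Möbius map taking these three disks to the model triple. Then $f=F\circ g$ on an open set, and hence everywhere by analyticity. So $g(\Lambda)$ is the model gasket. The converse is immediate. ∎
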